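# Wigner crystallization in one dimension and Schulz's law for the electron gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1993 Schulz predicted that density oscillations in the ground state of the one-dimensional electron gas with $1/|x|$ repulsion decay like $\exp(-c\sqrt{\log x})$, more slowly than any power. He also predicted a true crystal when the repulsion decays more slowly than $1/|x|$. For $1/|x|$ at low density, we prove that the structure factor has a peak of height $N\exp(-(c+o(1))\sqrt{\log N})$, and we identify $c$. At every density, the same law holds for centres of mass of neighbouring electrons, and the number variance grows like $\sqrt{\log L}$. For Riesz repulsion with exponent $-1<s<1$, we prove that the ground state breaks translation symmetry at every density.

## 1. Introduction

### The model

Fix $-1<s\le1$ and $\lambda>0$. Let $g(x)=|x|^{-s}/s$, with $g(x)=-\log|x|$ if $s=0$. For $N\ge2$ particles on the circle $\mathbb R/N\mathbb Z$, put
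$$g_N(x)=g(x)+\sum_{n\ge1}\big[g(x+nN)+g(x-nN)-2g(nN)\big],$$
$$H=-\tfrac12\sum_{j=1}^N\partial_j^2+U,\qquad U=\lambda\sum_{i<j}g_N(x_i-x_j).$$
A uniform neutralizing background only adds a constant. The mean spacing has been scaled to one, so large $\lambda$ means low density.

The form domain consists of the symmetric $H^1$ functions that vanish when two particles meet. Let $\Psi$ be the normalized ground state and $E_0$ its energy. Unless indicated otherwise, expectations and norms of random variables refer to $\Psi^2$.

This is also the position density of the ground state of spinless fermions, with periodic boundary conditions for odd $N$ and antiperiodic ones for even $N$ [G].

For $s=1$ the model is the strictly one-dimensional electron gas, with $\lambda=2r_s$ in the usual notation. Vanishing at collisions is then automatic, because $1/|x|$ is not integrable. Every periodic ground state of $N$ spin-$\frac12$ electrons has position density $\Psi^2$. Indeed, taking the pointwise norm over spins does not raise the energy. The energy $E_0$ is attained by multiplying $\Psi$, in the ordered sector, by a spin vector on which the cyclic shift acts as $(-1)^{N-1}$.

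Lift the configuration to $\mathbb R$, so that $x_j<x_{j+1}$ and $x_{j+N}=x_j+N$. Let $\mathcal N_L$ be the number of particles in $(0,L]$. Define
$$S(q)=\frac1N\,\mathbb E\Big|\sum_{j=1}^Ne^{iqx_j}\Big|^2,\qquad 
B_m(L)=\mathbb E\Big|\frac1L\sum_{j:\,0<x_j\le L}\exp\Big(2\pi i\,\frac{x_j+\dots+x_{j+m-1}}m\Big)\Big|^2 .$$
Thus $B_1(L)$ is the average of $e^{2\pi i(x-y)}\langle\rho(x)\rho(y)\rangle$ over $(0,L]^2$, where $\rho$ is the particle density. In particular $B_1(N)=S(2\pi)/N$.

### Previous results

Using bosonization, Schulz [S] predicted that for $1/|x|$ repulsion the correlation $\langle\rho(x)\rho(0)\rangle$ contains a term $A\cos(2\pi x)e^{-4c\sqrt{\log x}}$. The resulting peak $S(2\pi)\approx Ne^{-4c\sqrt{\log N}}$ has been tested numerically [FOPZ, CSS]. He also predicted true long-range order for more slowly decaying repulsion; see also [DaDu].

The rigorous quantum results concern the potential $-|x|$, that is, $s=-1$. There the energy is exactly quadratic on ordered configurations. Brascamp and Lieb [BL1] proved crystallization at low density, and Jansen and Jung [JJ] proved symmetry breaking at all densities.

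More is known for classical gases at positive temperature:

- Symmetry breaking is due to Kunz [K] and Aizenman–Martin [AM] for $s=-1$, and to Dereudre–Digneaux [DeDi] for $-2<s\le-1$.
- For $-1<s<0$, Pei [P] recently proved uniform displacement bounds, and a Bragg peak at low temperature.
- For $0<s<1$, Boursier [Bou] proved that the thermodynamic limit exists and has number variance of order $L^s$.

I know of no earlier proof of either of Schulz's predictions for any $s\in(-1,1]$.

### New results

Put
$$\gamma(L)=\frac1\pi\sqrt{\frac{2\log L}{\lambda}} .$$
Throughout, $L$ is an integer and all constants are independent of $N$.

**Theorem 1 (Schulz's law).** *Let $s=1$. For every $\lambda>0$ and $m\ge1$ there are $C,L_0$ such that, for $L_0\le L\le N$,*
$$B_m(L)\le\exp\big(-2\pi^2\gamma(L)+C(\log L)^{1/3}\big).$$
*There is a finite $m_0(\lambda)$ such that, if $m\ge m_0(\lambda)$, then also*
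$$B_m(L)\ge\exp\big(-2\pi^2\gamma(L)-C(\log L)^{1/3}\big).$$
*There is an absolute constant $\lambda_0$ such that $m_0(\lambda)=1$ for $\lambda\ge\lambda_0$. For such $\lambda$,*
$$S(2\pi)=N\exp\Big(-2\pi\sqrt{2\lambda^{-1}\log N}+O\big((\log N)^{1/3}\big)\Big).$$

**Theorem 2 (fluctuations).** *Let $s=1$ and $\lambda>0$. For $2\le L\le N/2$, both $\operatorname{Var}\mathcal N_L$ and the variance of the $L$-th neighbour distance $x_L-x_0$ equal $\gamma(L)+O((\log L)^{1/3})$.*

Here the labels are chosen so that the gaps form a stationary sequence, as in Section 2.

**Theorem 3 (Wigner crystal).** *Let $-1<s<1$. For all $\lambda>0$ and all $m,N$,*
$$B_m(N)\ge1-C_s\lambda^{-1/2}m^{-(1-s)/2}.$$
*In particular, $S(2\pi)\ge N/2$ at low density. For every $\lambda>0$, each weak limit point of the law of $\sum_j\delta_{x_j}$ as $N\to\infty$ has the form $\int_0^1P_\theta\,d\theta$. Here $P_0$ is invariant under integer translations, $P_\theta$ is its translate by $\theta$, and the $P_\theta$, $0\le\theta<1$, are mutually singular.*

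Theorem 1 treats the oscillating correlation in averaged form, not pointwise. Its lower bound for $m=1$ is proved only at low density.

### Method

We use a convexity structure that Erdős and Yau [EY] used in proving gap universality for random matrices. On ordered configurations, the Hessian of the energy generates a long-range random walk on the particle labels, with random rates. By the Helffer–Sjöstrand representation [HS], this walk governs covariances. In [EY], observables of the gaps see only oscillations of its kernel, and these can be controlled scale by scale from averaged bounds on the rates.

A Hessian of the same kind appears in the imaginary-time path integral, where the walk moves in labels and time. We need only the variational consequence of the representation, the Brascamp–Lieb inequality. That inequality was combined with electrical network estimates in [MP] for random surfaces and in [P] for the classical Riesz gas. Proposition 4 is a quantum counterpart of Pei's estimate.

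For $s=1$, the $k$-th dyadic scale of the network has resistance of order $k^{-1/2}$. The displacement variance then diverges, so it gives no lower bound on the order parameter. The main new step, in Sections 5 and 6, is a recursion over scales whose errors are small *relative to the order parameter itself*.

## 2. Convexity in imaginary time

Write $x_j=j+\theta+u_j$, where $u$ lies in the space $V$ of $N$-periodic sequences with mean zero. The ordering constraint says that $u$ belongs to the bounded open simplex
$$\mathcal D=\{u\in V:\ u_{j+1}-u_j>-1\text{ for all }j\}.$$
Shifting the labels by one adds $1$ to $\theta$ and shifts $u$ cyclically. We fix the labels by requiring $\theta\in[0,1)$.

In these coordinates $H=-\frac1{2N}\partial_\theta^2+K$, where $K=-\frac12\Delta_V+U$ has Dirichlet conditions on $\mathcal D$. The positive normalized ground state $\psi$ of $K$ is unique, hence invariant under cyclic shifts. So $\Psi$ is proportional to $\psi(u)$. Therefore $\theta$ is uniform and independent of $u$, and $(u_j)$ is stationary with mean zero. Put
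$$X_k=x_k-x_0,\qquad Y_k=X_k-k=u_k-u_0,\qquad\sigma_k=\|Y_k\|_2 .$$
Unfolding the sum defining $g_N''$ gives
$$U''[v,v]=\sum_{i=1}^N\sum_{j>i}c_{ij}(v_j-v_i)^2,\qquad c_{ij}=\lambda(s+1)(x_j-x_i)^{-s-2},\tag{1}$$
where $v$ is extended periodically and $j$ runs over all integers greater than $i$.

For $\beta>0$, $M\ge3$ and $\tau=\beta/M$, let $\nu$ be the probability measure on $\mathcal D^M$ with density proportional to $e^{-A}$, where
$$A=\sum_{t\in\mathbb Z/M\mathbb Z}\Big[\frac{|u^{t+1}-u^t|^2}{2\tau}+\tau U(u^t)\Big].$$
It is invariant under shifts of labels and of time.

With $N$ fixed, let $M\to\infty$ and then $\beta\to\infty$. The law of $u^0$ converges to $\psi^2$ in total variation. To see this, note that its density at $u$ is proportional to the expectation of
$$\prod_t\mathbf 1_{\mathcal D}(\omega_{t\tau})\,e^{-\tau U(\omega_{t\tau})}$$
for a Brownian bridge $\omega$ from $u$ to $u$ in time $\beta$. The potential is continuous in $\mathcal D$ and bounded below. Almost surely the bridge either stays in $\mathcal D$ or leaves its closure. By bounded convergence and the Feynman–Kac formula, the density tends to $e^{-\beta K}(u,u)/\operatorname{Tr}e^{-\beta K}$. This tends to $\psi^2$ in $L^1$ as $\beta\to\infty$. We call this double limit the *ground state limit*.

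The Hessian of $A$ is the positive definite form on $V^M$
$$Q(v)=\sum_t\Big[\tau^{-1}|v^{t+1}-v^t|^2+\tau\sum_{i=1}^N\sum_{j>i}c^t_{ij}(v_j^t-v_i^t)^2\Big].$$
We use two standard facts about log-concave measures.

**Brascamp–Lieb inequality** ([BL2]; see [BoL] for convex domains). For smooth real $F$, one has $\operatorname{Var}_\nu F\le\mathbb E_\nu\langle\nabla F,Q^{-1}\nabla F\rangle$. Hence, for any random variable $R\ge0$,
$$|dF(v)|^2\le R\,Q(v)\ \text{ for all }v\quad\Longrightarrow\quad\operatorname{Var}_\nu F\le\mathbb E_\nu R.\tag{2}$$
For complex $F$ this holds with $2\mathbb E_\nu R$ on the right.

**Borell's lemma** [Bor]. Under a log-concave probability measure, every affine function $Y$ satisfies
$$\|Y\|_p\le C_p\|Y\|_1\qquad(1\le p<\infty),\tag{3}$$
with $C_p$ depending only on $p$. Since $\mathcal D$ is bounded, (3) passes to the ground state for affine functions of $u$.

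Let $\Gamma$ be the set of nonzero $q\in\frac{2\pi}N\mathbb Z\cap(-\pi,\pi]$, and put $G(q)=N^{-1}\mathbb E|\sum_{j=1}^Nu_je^{iqj}|^2$.

**Proposition 4.** *For $q\in\Gamma$,*
$$G(q)\le\frac1{2\Omega(q)},\qquad\text{where}\quad\Omega(q)^2=2\lambda(s+1)\sum_{k\ge1}\frac{1-\cos kq}{\mathbb EX_k^{s+2}} .$$

*Proof.* Write $Q(v)=\sum_ec_e(\nabla_ev)^2$, summing over spatial and temporal edges. Let $\bar Q$ be the deterministic form with conductances $\bar c_e=1/\mathbb E_\nu[c_e^{-1}]$. Any real linear functional can be written as $F(v)=\bar Q(y,v)$ with $y\in V^M$. By Cauchy–Schwarz,
$$F(v)^2\le\Big(\sum_e\bar c_e^{\,2}c_e^{-1}(\nabla_ey)^2\Big)Q(v).$$
The first factor has mean $\bar Q(y,y)$. So (2) shows that the covariance matrix of $\nu$ is at most $\bar Q^{-1}$.

The form $\bar Q$ is diagonal in Fourier variables. Define $G_\nu$ and $\Omega_\nu$ using the law of $u^0$. Then
$$G_\nu(q)\le\frac1\beta\sum_{n\in\mathbb Z/M\mathbb Z}\frac1{\tau^{-2}(2-2\cos(2\pi n/M))+\Omega_\nu(q)^2}.$$
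Jensen's inequality gives $\mathbb E_\nu X_k^{s+2}\ge k^{s+2}$. Hence $\Omega_\nu\to\Omega$ in the ground state limit, by dominated convergence. The right side then tends to $\frac1{2\pi}\int_{\mathbb R}(p^2+\Omega^2)^{-1}dp=1/(2\Omega)$. ∎

By (3), $\mathbb EX_k^{s+2}\le C(\mathbb EX_k)^{s+2}=Ck^{s+2}$. Put $\Lambda(q)=\log(2\pi/|q|)$. Keeping the terms with $k\le\pi/|q|$ gives
$$\Omega(q)^2\ge c_s\lambda|q|^{1+s}\quad(s<1),\qquad\quad\Omega(q)^2\ge c\lambda q^2\Lambda(q)\quad(s=1).\tag{4}$$

For the rest of the paper, put
$$w_j=\frac{u_j+\dots+u_{j+m-1}}m,\qquad z_j=e^{2\pi iw_j}.$$
The summands in $B_m$ equal $z_j$ times a phase that does not depend on $j$.

## 3. Proof of Theorem 3

Proposition 4 and (4) give
$$\mathbb Ew_0^2\le\frac1N\sum_{q\in\Gamma}G(q)\min\Big(1,\frac{\pi^2}{m^2q^2}\Big)\le C_s\lambda^{-1/2}m^{-(1-s)/2}.\tag{5}$$
The first claim follows, because $B_m(N)\ge|\mathbb Ez_0|^2\ge1-4\pi^2\mathbb Ew_0^2$.

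Take a subsequence along which the point processes converge. By (5) with $m=1$, we may assume that $(u_j)$ converges in law to a stationary sequence. The limit satisfies (5) and $u_{j+1}-u_j\ge-1$. By Chebyshev's inequality, the probability that some particle with $|j|>R$ lies in a given compact set is $O(1/R)$, uniformly in $N$. So the limiting law is $\int_0^1P_\theta\,d\theta$, where $P_\theta$ is the law of $\sum_j\delta_{j+\theta+u_j}$. Stationarity of $u$ makes $P_\theta$ invariant under integer translations.

We recover $\theta$ by an ergodic average, as in [DeDi]. By the ergodic theorem and (5), $n^{-1}\sum_{j=1}^nu_j\to0$ almost surely. Let $y_1\le y_2\le\cdots$ be the points in $(0,\infty)$. Under $P_\theta$ we have $y_j=j+J+\theta+u_{j+J}$ for a random integer $J$. Hence
$$\lim_{n\to\infty}\frac1n\sum_{j=1}^n(y_j-j)\equiv\theta\pmod 1\qquad P_\theta\text{-almost surely}.$$
So the $P_\theta$ are mutually singular. ∎

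## 4. Proof of Theorem 2

From now on $s=1$. In this section constants may depend on $\lambda$, except in (6) and (7). Put $f(q)=|q|^{-1}\Lambda(q)^{-1/2}$, which is decreasing on $(0,\pi]$.

### 4.1 Upper bound

For $1\le k\le N/2$,
$$\frac1N\sum_{q\in\Gamma}(1-\cos kq)f(q)=\frac2\pi\sqrt{\log k}+O(1),\qquad\frac1N\sum_{q\in\Gamma}\frac{f(q)}{\Lambda(q)}=O(1).\tag{6}$$
In the first sum, the terms with $|q|\le2\pi/k$ contribute $O(1)$. On the remaining range $f\le Ck$, and the partial sums of $\cos kq$ are at most $1/\sin(\pi k/N)\le N/(2k)$ in modulus. By Abel summation, the cosine part is $O(1)$. What remains is $\pi^{-1}\int_{2\pi/k}^\pi f+O(1)$ when $k\ge2$, which gives the first formula. The second follows by dyadic decomposition, since $\sum n^{-3/2}<\infty$.

We have $\sigma_k^2=\frac2N\sum_{q\in\Gamma}(1-\cos kq)G(q)$, which depends only on the distance from $k$ to $N\mathbb Z$. So Proposition 4, (4) and (6) give, with an absolute constant,
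$$\sigma_k^2\le C\lambda^{-1/2}\sqrt{\log 2k}\qquad(k\ge1).\tag{7}$$
By (3) and (7), $\mathbb EX_k^3=k^3+3k\sigma_k^2+\mathbb EY_k^3\le k^3+Ck^2$. Thus $1/\mathbb EX_k^3\ge k^{-3}-Ck^{-4}$. Splitting the next sum at $k=\pi/|q|$ shows that
$$4\lambda\sum_{k\ge1}\frac{1-\cos kq}{k^3}=2\lambda q^2\Lambda(q)+O(q^2).\tag{8}$$
Therefore $\Omega^2\ge2\lambda q^2\Lambda-Cq^2$. Together with (4), this gives $1/\Omega\le f/\sqrt{2\lambda}+Cf/\Lambda$. By (6),
$$\sigma_L^2\le\gamma(L)+C.\tag{9}$$

### 4.2 Lower bound

Let $h_k(y)=(y-k)^2/(k^2y)$, which is $1/y$ minus its tangent at $k$. Then
$$U(u)-U(0)=\lambda\sum_{i=1}^N\sum_{k\ge1}h_k(x_{i+k}-x_i).$$
Indeed, both sides have Hessian (1) and vanish to first order at $u=0$.

As a trial state, take the symmetrization of $\prod_j\phi(x_j-j)$, with $\phi$ a fixed smooth function supported in $(-\frac14,\frac14)$. It shows that $E_0\le U(0)+CN$. Since $h_k\ge0$,
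$$\int|\nabla\Psi|^2\le CN,\qquad\sum_{k\ge1}\mathbb Eh_k(X_k)\le C.\tag{10}$$

We next prove a variational form of the third-moment sum rule (compare [Pu]). Fix $q\in\Gamma$ and a phase $\alpha$, and put
$$\zeta(x)=\cos(qx+\alpha),\qquad F=q^{-1}\sum_{j=1}^N\sin(qx_j+\alpha).$$
The function $F\Psi$ is in the domain of $H$, and
$$\chi:=(H-E_0)F\Psi=-\sum_j\big(\zeta(x_j)\partial_j+\tfrac12\zeta'(x_j)\big)\Psi .$$
Let $\mu_p$ be the $p$-th moment of the spectral measure of $H-E_0$ in the vector $F\Psi$. By translation invariance, these moments do not depend on $\alpha$, and
$$\mu_0=\frac{NS(q)}{2q^2},\qquad\mu_1=\tfrac12\mathbb E|\nabla F|^2=\frac N4 .$$

To bound $\mu_3$, let $T_t$ map each $x_j$ to $x_j+t\zeta(x_j)$, and put $J_j=1+t\zeta'(x_j)$. For small $t$, define
$$\Psi_t(T_tx)=\Psi(x)\prod_jJ_j^{-1/2}.$$
This function is normalized and lies in the form domain. Also $(\Psi_t-\Psi)/t\to\chi$ in $L^2$. Its energy is
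$$E(t)=\frac12\sum_j\int J_j^{-2}\Big|\partial_j\Psi-\frac{t\zeta''(x_j)}{2J_j}\Psi\Big|^2+\mathbb E\,U(T_tx).$$
This is $C^2$ near $t=0$. Indeed, $\zeta$ is Lipschitz, so the first two $t$-derivatives of each pair potential are bounded by a multiple of the inverse distance. That is integrable by (10).

Since $(H-E_0)\Psi=0$, the quadratic form of $H-E_0$ takes the value $E(t)-E_0$ at $\Psi_t-\Psi$. The form is lower semicontinuous, and $E(t)$ is minimal at $t=0$. Hence $\mu_3\le\frac12E''(0)$.

The kinetic part of $\frac12E''(0)$ is at most $C(q^2\int|\nabla\Psi|^2+q^4N)\le Cq^2N$. For the potential part, use (1) and average over $\alpha$. The average of $(\zeta(x)-\zeta(y))^2$ is $1-\cos q(x-y)$. Therefore
$$\mu_3\le\frac N4\Big(4\lambda\sum_{k\ge1}\mathbb E\,p(X_k)+Cq^2\Big),\qquad p(y)=\frac{1-\cos qy}{y^3}.$$
We have $p(y)\le q^2/(2y)$ and $|p'(y)|\le3q^2/y^2$. Treating $y\ge k/2$ and $y<k/2$ separately gives
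$$p(y)\le p(k)+12q^2k^{-2}|y-k|+2q^2h_k(y).$$
By (7), (8) and (10), it follows that $\mu_3\le\frac N4q^2(2\lambda\Lambda+C)$. Hölder's inequality $\mu_1^3\le\mu_0^2\mu_3$ now yields
$$\frac{2S(q)}{q^2}\ge\frac1{|q|\sqrt{2\lambda\Lambda(q)+C}}\ge\frac{f(q)}{\sqrt{2\lambda}}-\frac{Cf(q)}{\Lambda(q)} .$$
Apply Parseval's identity, discard the nonnegative terms with $q\notin\Gamma$, and use (6):
$$\operatorname{Var}\mathcal N_L=\frac1N\sum_{q\in\frac{2\pi}N\mathbb Z\setminus\{0\}}(1-\cos qL)\frac{2S(q)}{q^2}\ge\gamma(L)-C.\tag{11}$$

### 4.3 Comparing the two variances

The number of $j$ for which both $x_j$ and $x_{j+k}$ lie in $(0,L]$ is $(\mathcal N_L-k)_+$. Averaging over translations gives
$$\mathbb E(\mathcal N_L-k)_+=\mathbb E(L-X_k)_+ .$$
Subtracting $L-k$ gives $\mathbb E(k-\mathcal N_L)_+=\mathbb E(X_k-L)_+$. Every integer $y$ satisfies $y^2=|y|+2\sum_{j\ge1}(|y|-j)_+$. Consequently
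$$\operatorname{Var}\mathcal N_L=\mathbb E|Y_L|+2\sum_{j\ge1}\mathbb E(-Y_{L+j}-j)_++2\sum_{j=1}^{L-1}\mathbb E(Y_{L-j}-j)_+ .$$
Since $|Y_{L\pm j}-Y_L|$ has the law of $|Y_j|$,
$$\mathbb E(\mp Y_{L\pm j}-j)_+\le\mathbb E(\mp Y_L-j+j^{1/3})_++\mathbb E(|Y_j|-j^{1/3})_+ .$$
The last term is at most $j^{-4/3}\mathbb E|Y_j|^5$, which is summable by (3) and (7).

The sum $2\sum_{j\ge1}(y-j+j^{1/3})_+$ vanishes for $y\le0$. For $y>0$, only indices $j\le2y+3$ contribute, so it is at most
$$\big(y+(2y+3)^{1/3}\big)^2\le y^2+C(1+y)^{4/3}.$$
Thus
$$\operatorname{Var}\mathcal N_L\le\sigma_L^2+C(1+\sigma_L)^{4/3}\le\sigma_L^2+C(\log L)^{1/3}\qquad(2\le L\le N).\tag{12}$$
Theorem 2 follows from (9), (11) and (12). ∎

## 5. A multiscale Poincaré inequality

In this section and in Sections 6.1 and 6.2, constants depend only on a positive lower bound for $\lambda$. In particular, they do not depend on $m$.

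For an interval $J$ of labels, let $v_J$ be the mean of a sequence $v$ over $J$. If $J$ has left and right halves $J^-$ and $J^+$, put $\partial_Jv=v_{J^+}-v_{J^-}$. Let $I$ be an interval of $2^n\le N$ labels, and let $\mathcal J_k$ be its partition into intervals of length $2^k$. Put $\varepsilon_k=k^{-1/4}$.

**Proposition 5.** *Let $F$ be a smooth complex function of $(w_j)_{j\in I}$. Suppose that*
$$dF(\eta)=\sum_{k=1}^n\sum_{J\in\mathcal J_k}\alpha_J\,\partial_J\eta$$
*for bounded functions $\alpha_J$ of $w$. Then, in the ground state,*
$$\|F-\mathbb EF\|_2\le C\sum_{k=1}^n\varepsilon_k\Big(\sum_{J\in\mathcal J_k}\big(\|\alpha_J\|_2^2+2^{-k}\|\alpha_J\|_\infty^2\big)\Big)^{1/2}.$$

*Proof.* We work under $\nu$, with $F$ evaluated at time $0$. Take $\beta\ge2N$ large, and then $M\ge\beta$ large. By (3), (7) and the ground state limit, we may assume that $\mathbb E_\nu Y_\kappa^4\le C\kappa^2$ for $1\le\kappa\le N$.

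Let $J$ be any interval of length $\ell=2^k\le N$, with $k\ge1$. Put
$$P_J^t=\sum_{\substack{i,j\in J\\ i<j}}c_{ij}^t(v_j^t-v_i^t)^2,\qquad Q_J(v)=\sum_t\Big[\tau P_J^t+\tau^{-1}\sum_{j\in J}(v_j^{t+1}-v_j^t)^2\Big].$$
We first construct a random $\rho_J\ge0$ such that
$$(\partial_Jv^0)^2\le\rho_JQ_J(v)\ \text{ for all }v,\qquad\mathbb E_\nu(\rho_J-C\varepsilon_k^2)_+\le C\varepsilon_k^22^{-k}.\tag{13}$$

*Step 1: a fixed time.* Let $r_0=2^{\lfloor k/2\rfloor}$. For a power of two $r\in[r_0,\ell/2]$, cut $J$ into blocks of length $r$. The quantity $|\partial_Jv|$ is at most the total variation of the sequence of block means. Therefore
$$|\partial_Jv|\le r^{-2}\sum_{\substack{i,j\in J\\0<j-i<2r}}|v_j-v_i| .$$
There are at least $k/2$ such values of $r$. Averaging over them gives
$$|\partial_Jv|\le\frac Ck\sum_{i<j}\frac{|v_j-v_i|}{\kappa_{ij}^2},\qquad\kappa_{ij}=\max(j-i,r_0),$$
where $i,j$ range over $J$. Cauchy–Schwarz and the ordering of the particles give
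$$(\partial_Jv^t)^2\le R^tP_J^t,\qquad R^t=\frac C{k^2}\sum_{i<j}\frac1{\kappa_{ij}}\Big(\frac{x^t_{i+\kappa_{ij}}-x^t_i}{\kappa_{ij}}\Big)^3 .$$
We have $\sum_{i<j}\kappa_{ij}^{-1}\le C\ell k$. Moreover, for $r_0\le\kappa\le\ell$,
$$\mathbb E_\nu\big((X_\kappa/\kappa)^3-8\big)_+\le8\kappa^{-4}\,\mathbb E_\nu Y_\kappa^4\le C/\ell .$$
Hence $\mathbb E_\nu(R^t-C\ell/k)_+\le C/k$.

*Step 2: averaging over time.* Put $T=\ell/\sqrt k$ and $M'=\lceil T/\tau\rceil$. Then $T\le M'\tau\le2T$ and $M'\le M$. Let $\bar R$ be the mean of $R^t$ over $0\le t<M'$, and write $y^t=\partial_Jv^t$. We have
$$|y^0|\le\frac1{M'}\sum_{t<M'}|y^t|+\sum_{t<M'}|y^{t+1}-y^t|,\qquad|y^{t+1}-y^t|^2\le\frac4\ell\sum_{j\in J}(v_j^{t+1}-v_j^t)^2 .$$
By Cauchy–Schwarz, $(y^0)^2\le\rho_JQ_J(v)$ with $\rho_J=\bar R/T+8T/\ell$. Step 1 and convexity of the positive part give (13).

*Step 3: summing over intervals.* A variation $v$ of the path induces a variation $\eta$ of $w$ with
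$$\partial_J\eta=\frac1m\sum_{p=0}^{m-1}\partial_{J+p}v^0 .$$
For fixed $k$ and $p$, the intervals $J+p$ are disjoint modulo $N$. So $\sum_{J\in\mathcal J_k}Q_{J+p}\le Q$. By Jensen and Cauchy–Schwarz,
$$\Big|\sum_{J\in\mathcal J_k}\alpha_J\partial_J\eta\Big|^2\le\mathcal R_k\,Q(v),\qquad\mathcal R_k=\frac1m\sum_{p=0}^{m-1}\sum_{J\in\mathcal J_k}|\alpha_J|^2\rho_{J+p}.$$
By (13),
$$\mathbb E_\nu\big[|\alpha_J|^2\rho_{J+p}\big]\le C\varepsilon_k^2\big(\mathbb E_\nu|\alpha_J|^2+2^{-k}\|\alpha_J\|_\infty^2\big).$$
Apply (2) with $R=(\sum_k\mathcal R_k^{1/2})^2$ and use Minkowski's inequality. The resulting bound involves only the law of $u^0$, so it passes to the ground state limit. ∎

## 6. Proof of Theorem 1

### 6.1 A recursion for the order parameter

For an interval $I$, put
$$Z_I=z_I\,e^{-2\pi iw_I}.$$
This has the same modulus as the order parameter $z_I$, but it depends only on the gaps. For $I=I_n=\{1,\dots,2^n\}$ with $2^n\le N$, define
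$$b_n=\|z_I\|_2,\qquad e_n=\|Z_I-\mathbb EZ_I\|_2,$$
and, for $n\ge1$,
$$a_n=\|\partial_Iz\|_2,\qquad d_n=\|\partial_Iw\|_2 .$$
Then $b_0=1$ and $e_0=0$. We also use the envelope
$$b_n^*=\max_{0\le k\le n}2^{-(n-k)/8}b_k .$$
It satisfies $2^{-n/8}\le b_n^*\le1$, and $b_k^*\le2^{(n-k)/8}b_n^*$ for $k\le n$.

**Lemma 6.** *For $n\ge1$ we have $d_n\le C\varepsilon_n$, $a_n\le C\varepsilon_nb_n^*$, and*
$$\big|b_n^2-(1-\pi^2d_n^2)\,b_{n-1}^2\big|\le C_0\,\varepsilon_n^3\,(b_{n-1}^*)^2.\tag{14}$$

*Proof.* Proposition 5 with $F=\partial_Iw$ gives $d_n\le C\varepsilon_n$. Put $t_n=\|e^{2\pi i\partial_Iw}-1\|_2$. By Taylor's formula and (3),
$$t_n\le2\pi d_n,\qquad t_n^2=4\pi^2d_n^2+O(\varepsilon_n^4).\tag{15}$$
The parallelogram law and stationarity give
$$b_n^2=b_{n-1}^2-\tfrac14a_n^2.\tag{16}$$
Next,
$$|\partial_Iz|=\big|Z_{I^+}e^{2\pi i\partial_Iw}-Z_{I^-}\big|.$$
The variables $Z_{I^+}$ and $Z_{I^-}$ have the same mean, whose modulus is within $e_{n-1}$ of $b_{n-1}$. Replacing both by this mean, and using $t_n\le2$, we obtain
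$$|a_n-t_nb_{n-1}|\le4e_{n-1}.\tag{17}$$

It remains to bound $e_n$. For any two sequences $y,\eta$, the Haar expansion on $I$ reads
$$(y\eta)_I-y_I\eta_I=\frac14\sum_{k=1}^n2^{k-n}\sum_{J\in\mathcal J_k}\partial_Jy\,\partial_J\eta.\tag{18}$$
Direct differentiation gives
$$dZ_I(\eta)=2\pi i\,e^{-2\pi iw_I}\big((z\eta)_I-z_I\eta_I\big).$$
So Proposition 5 applies with $|\alpha_J|=\frac\pi2\,2^{k-n}|\partial_Jz|$. Since $|\partial_Jz|\le2$ and $\mathcal J_k$ has $2^{n-k}$ elements,
$$e_n\le C\sum_{k=1}^n2^{-(n-k)/2}\,\varepsilon_k\,\big(a_k+2^{-k/2}\big).\tag{19}$$

We use (19) twice. Note that $2^{-k/2}\le C\varepsilon_kb_k^*$, and that
$$\sum_{k=1}^n2^{-3(n-k)/8}\varepsilon_k^p\le C\varepsilon_n^p\qquad(p=1,2).$$
First insert the trivial bound $a_k\le2b_{k-1}\le Cb_k^*$ into (19). This gives $e_n\le C\varepsilon_nb_n^*$. By (15) and (17), $a_n\le C\varepsilon_nb_n^*$. Inserting this improved bound into (19) gives $e_n\le C\varepsilon_n^2b_n^*$.

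Now (15) and (17) yield
$$a_n^2=4\pi^2d_n^2\,b_{n-1}^2+O\big(\varepsilon_n^3(b_{n-1}^*)^2\big).$$
Substituting into (16) proves (14). ∎

### 6.2 Solving the recursion

Choose $n_0\ge1$, independent of $m$ and $N$, such that
$$\pi^2d_n^2+4C_0\varepsilon_n^3\le1-2^{-1/4}\qquad(n>n_0).$$
Put $\Sigma_n=\pi^2\sum_{k=1}^nd_k^2$.

Since $b_n^*=\max(b_n,2^{-1/8}b_{n-1}^*)$, (14) gives, for $n>n_0$,
$$(b_n^*)^2\le(1-\pi^2d_n^2+C_0\varepsilon_n^3)(b_{n-1}^*)^2 .$$
As $\sum_{k\le n}\varepsilon_k^3\le Cn^{1/4}$, we obtain for every $m$
$$(b_n^*)^2\le\exp(-\Sigma_n+Cn^{1/4}).\tag{20}$$

For the lower bound, suppose that $n>n_0$ and $b_{n-1}\ge b_{n-1}^*/2$. Then (14) gives
$$b_n^2\ge(1-\pi^2d_n^2-4C_0\varepsilon_n^3)\,b_{n-1}^2\ge2^{-1/4}b_{n-1}^2,$$
and hence $b_n\ge b_n^*/2$. By induction, **if $b_{n_0}\ge\frac12$**, then for all $n\ge n_0$
$$b_n\ge\tfrac12b_n^*,\qquad b_n^2\ge\exp(-\Sigma_n-Cn^{1/4}).\tag{21}$$

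To check the starting condition, note that $w_1-w_0=Y_m/m$. Using $\cos y\ge1-y^2/2$ and (7),
$$b_{n_0}^2\ge1-2\pi^24^{n_0}\frac{\sigma_m^2}{m^2}\ge1-\frac{C\,4^{n_0}}{m\sqrt\lambda}.$$
So (21) holds for all $m\ge m_0(\lambda)$. For $\lambda\ge1$, both $C$ and $n_0$ are absolute. Thus we may take $m_0(\lambda)=1$ once $\lambda$ exceeds an absolute constant $\lambda_0$.

### 6.3 Identifying the exponent

From now on, constants may depend on $\lambda$ and $m$. Taking $y=\eta=w$ in (18) gives
$$\Sigma_n=2\pi^2\,4^{-n}\sum_{i,j\in I_n}\mathbb E(w_i-w_j)^2 .$$
By (7), $\|w_j-u_j\|_2\le C$. Hence $\mathbb E(w_i-w_j)^2=\sigma_{|i-j|}^2+O(n^{1/4})$.

For all but a fraction $O(1/n)$ of the pairs, the distance from $i-j$ to $N\mathbb Z$ lies in $[2^n/n,2^n]$. For these pairs, Theorem 2 gives $\sigma_{|i-j|}^2=\gamma(2^n)+O(n^{1/3})$. By (7), the other pairs contribute $O(1)$ to the average. Thus
$$\Sigma_n=2\pi^2\gamma(2^n)+O(n^{1/3}).\tag{22}$$

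### 6.4 General lengths

Let $2^n\le L<2^{n+1}$ and $L\le N$. For $p\le n$, an interval $J$ of length less than $2^{p+1}$ splits into intervals whose lengths are distinct powers of two. Therefore
$$\Big\|\sum_{j\in J}z_j\Big\|_2\le\sum_{k\le p}2^kb_k\le C\,2^n\,2^{-7(n-p)/8}\,b_n^*.\tag{23}$$
In particular, $\|z_{[1,L]}\|_2\le Cb_n^*$.

For the reverse bound, fix $r\ge1$. Cut $[1,L]$ into consecutive blocks of length $2^{n-r}$ and a shorter remainder. The means of $z$ on adjacent blocks differ in $L^2$ by $a_{n-r+1}\le C_r\varepsilon_nb_n^*$. Also, $z_{I_n}$ is the average of the first $2^r$ block means. Bounding the remainder by (23), we get
$$\|z_{[1,L]}-z_{I_n}\|_2\le\big(C2^{-7r/8}+C_r\varepsilon_n\big)b_n^* .$$
Choose $r$ large, and then $n$ large, so that the bracket is at most $\frac14$. Whenever (21) holds, it follows that $\|z_{[1,L]}\|_2\ge b_n/2$.

Since $\gamma(L)=\gamma(2^n)+O(1)$, (20)–(22) show that $\|z_{[1,L]}\|_2^2$ satisfies the bounds claimed for $B_m(L)$.

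### 6.5 From labels to spatial windows

Put $W_i=\sum_{j=i+1}^{i+L}z_j$, and let $i_0$ be the label with $x_{i_0}\le0<x_{i_0+1}$. The sum of $z_j$ over the particles in $(0,L]$ differs from $W_{i_0}$ by at most $|\mathcal N_L-L|$. By (7) and (12), this difference has $L^2$ norm $O(L^{1/2})$. Averaging over translations gives $\mathbb E|W_{i_0}|^2=\mathbb E[X_1|W_0|^2]$.

Take $r=\lceil L^{1/2}\rceil$. For $0\le j<r$ we have $\big||W_j|^2-|W_0|^2\big|\le4rL$. By stationarity and (7),
$$\mathbb E\big[(X_1-1)|W_0|^2\big]=\frac1r\sum_{j=0}^{r-1}\mathbb E\big[(u_{j+1}-u_j)|W_j|^2\big]=\frac1r\,\mathbb E\big[Y_r|W_0|^2\big]+O(rL)=O(L^{7/4}).$$
Hence
$$B_m(L)=\|z_{[1,L]}\|_2^2+O(L^{-1/4}).$$
The error is negligible compared with $e^{-C\sqrt{\log L}}$ for any fixed $C$. This proves both bounds in Theorem 1. The formula for $S(2\pi)$ is the case $m=1$, $L=N$. ∎
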